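\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cost}{\mathfrak{c}}
\newcommand{\reg}{\mathcal{G}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\dfc}{def}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\title[Localization without large coupling or ergodicity]{One-frequency localization on band lattices without large coupling or ergodicity}
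\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $W$ be a unitary operator on a band lattice with exponentially decaying entries. Its commutators with half-line projections have norm at most one. We prove that if these norms stay away from one, then $e^{2\pi i n\omega}W$ is dynamically localized for almost every frequency $\omega$. No smallness, randomness or stationarity of $W$ is assumed. In particular, the quantum kicked rotor is localized at every period and every kick strength, for almost every quasi-momentum. With no parameter excluded, we also show that the rotor is never ballistic at an irrational period, and that its energy grows at most polylogarithmically at a Diophantine period. Finally, a tangent potential of any nonzero strength makes the spectrum of any bounded block Jacobi operator pure point, for almost every frequency and phase.
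\end{abstract}

\maketitle

\section{Introduction and statement}\label{introduction}

A one-frequency block unitary operator is an operator $U_\omega$ on $\ell^2(\Z,\C^l)$ of the form
\begin{equation}\label{U-op}
[U_\omega\psi]_n:=e^{2\pi i n\omega}\sum_{m\in\Z}W(n,m)\,\psi_m .
\end{equation}
Here $l\in\N$ is the width of the band lattice, $\omega\in\T=\R/\Z$ is the frequency, and $W$ is a fixed unitary operator with $l\times l$ blocks $W(n,m)$. Examples include quantum walks in an electric field and the Floquet operator of the kicked rotor. Block Jacobi operators with a tangent potential reduce to~\eqref{U-op} by a Cayley transform.

For quasi-periodic Jacobi operators on a band lattice, localization at almost every frequency was proved at large coupling by J.~Bourgain and S.~Jitomirskaya~\cite{BJ} and by S.~Klein~\cite{Klein}. R.~Han and W.~Schlag~\cite{HS} replaced large coupling by the assumption that all the relevant Lyapunov exponents are positive. In these results every coefficient is generated by a torus translation. We show that for~\eqref{U-op} the single parameter $\omega$ produces localization by itself, on an essentially arbitrary background $W$.

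\smallskip

We write $e(x):=e^{2\pi ix}$ and identify functions on $\Z$ with multiplication operators. Thus $U_\omega=e(\omega X)W$, where $X(n):=n$. The coordinate projection onto a set $\Lambda\subset\Z$ is $\Pi_\Lambda$, and
$$\Pi_n:=\Pi_{\{n\}},\qquad P_j:=\Pi_{[j,\infty)},\qquad Q_j:=1-P_j .$$
An operator $W$ is \emph{local} if $\norm{W(m,n)}\le C_0\,e^{-\rho|m-n|}$ for some $C_0,\rho>0$. For a unitary $W$ put
$$\kappa_j:=\norm{[P_j,W]}=\max\{\norm{P_jWQ_j},\norm{Q_jWP_j}\}\le1 .$$
So $\kappa_j^2$ is the largest probability with which a state on one side of the cut at $j$ crosses it in one step.

\begin{definition}
A unitary operator $U$ is \emph{dynamically localized} if for all $m\in\Z$ and $p\in\N$
$$\sup_{|f|\le1}\norm{f(U)(n,m)}\le C_{m,p}\,(1+|n|)^{-p}\qquad(n\in\Z),$$
the supremum being over Borel functions. It is \emph{exponentially localized} if the right side can be replaced by $C_m e^{-\gamma|n|}$ for some $\gamma>0$.
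\end{definition}

In either case all moments of a finitely supported state stay bounded in time, so the spectrum is pure point by the RAGE theorem. Taking for $f$ the indicator of an eigenvalue, one gets an orthonormal basis of eigenvectors that decay faster than any power, respectively exponentially.

Our main result is the following.

\begin{theorem}\label{thm-main}
Let $W$ be a local unitary operator on $\ell^2(\Z,\C^l)$ with
\begin{equation}\label{assumption}
\sup_{j\in\Z}\ \norm{[P_j,W]}<1 .
\end{equation}
Then $U_\omega$ is dynamically localized for almost every $\omega\in\T$.
\end{theorem}

\begin{remark}
The threshold in~\eqref{assumption} is sharp. The shift has $\kappa_j=1$, and then $U_\omega$ has Lebesgue spectrum for every $\omega$. Nor is it enough that each $\kappa_j<1$. For a two-sided CMV matrix, $1-\kappa_j^2$ is the squared modulus of a Verblunsky coefficient. If these coefficients are summable, $U_\omega$ is a trace class perturbation of a sum of two shifts with phases, so it has absolutely continuous spectrum.
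\end{remark}

\begin{remark}
The closest earlier result is that of C.~Cedzich and A.~H.~Werner~\cite{CW}, who proved Anderson localization at almost every $\omega$ when $W$ is a translation invariant shift-coin walk with $l=2$. That model has $2\times2$ transfer matrices and an explicit Lyapunov exponent. In Theorem~\ref{thm-main} there is no base dynamics, and in general there are no transfer matrices.
\end{remark}

Next let $l=1$, and let $V\colon\T\to\R$ be any real analytic function, acting on $\ell^2(\Z)\simeq L^2(\T)$ by convolution. The \emph{quantum kicked rotor} is
$$U_{\alpha,\omega}:=e(\alpha X^2+\omega X)\,e^{-iV}.$$
Up to a constant phase this is $e^{-iT(X+\beta)^2/2}e^{-iV}$, where $T=-4\pi\alpha$ is the period, $\beta$ is the quasi-momentum and $\omega=2\alpha\beta$. The standard kick is $V(\theta)=\lambda\cos2\pi\theta$. We call $\alpha$ Diophantine if $\dist(k\alpha,\Z)\ge c\,k^{-r}$ for some $c,r>0$ and all $k\ge1$.

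\begin{theorem}\label{thm-rotor}
For every real analytic $V$, the operator $U=U_{\alpha,\omega}$ has the following properties.
\begin{enumerate}[(a)]
\item For every $\alpha$ and almost every $\omega$, it is dynamically localized. If $\alpha$ is irrational, it is exponentially localized for almost every $\omega$.
\item For every irrational $\alpha$ and every $\omega$, we have $\norm{U^{-t}XU^t-X}=o(t)$ as $t\to\infty$, and $U$ has no absolutely continuous spectrum.
\item For every Diophantine $\alpha$ and every $\omega$, there is $C<\infty$ such that $\norm{|X|^pU^t\delta_0}\le C_p(\log t)^{Cp}$ for all $p\in\N$ and $t\ge2$.
\end{enumerate}
\end{theorem}

\begin{remark}
Localization of the rotor under strong kicks was observed numerically in~\cite{CCIF} and related to Anderson localization in~\cite{FGP}. J.~Bourgain~\cite{Bourgain} proved it for small kicks, after removing a set of periods. For the self-adjoint model with a tangent potential that comes from~\cite{FGP}, localization was studied by J.~Shi and X.~Yuan~\cite{SY}. Recently Y.~Shi and L.~Wen~\cite{SW} obtained it in such a model at all couplings, for almost every value of the frequency and of a phase.

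Theorem~\ref{thm-rotor} applies to a prescribed period, such as the golden mean. Irrationality is needed in (b) because of the quantum resonances~\cite{IS}, and (a) cannot hold for all $\omega$ at Liouville periods~\cite{CG}. S.~De Bi\`evre and G.~Forni~\cite{DF} single out as the main open problem the case of strong kicks, $\omega=0$ and a quadratic irrational $\alpha$. There we obtain the polylogarithmic bound (c), but we do not prove that the energy is bounded.
\end{remark}

Finally we turn to self-adjoint operators. Let $H_0$ be any local self-adjoint operator on $\ell^2(\Z,\C^l)$, for instance a bounded block Jacobi operator. Let $\Phi_n$, $n\in\Z$, be any Hermitian $l\times l$ matrices, and set
$$[H(x,\omega)\psi]_n:=[H_0\psi]_n+\lambda\tan\big(\pi(x+n\omega+\Phi_n)\big)\,\psi_n .$$
For each $\omega$ this defines a self-adjoint operator for all but countably many $x$.

\begin{theorem}\label{thm-jacobi}
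For every $\lambda\ne0$ and almost every $(x,\omega)\in\T^2$, the operator $H(x,\omega)$ has pure point spectrum.
\end{theorem}

\begin{remark}
For quasi-periodic block Jacobi operators with meromorphic potentials, X.~Zhang~\cite{Zhang} proved localization at large coupling, following~\cite{Klein}. Unlike~\cite{BJ,Klein,HS,CW,SW,Zhang}, Theorems~\ref{thm-main} and~\ref{thm-jacobi} do not assert exponential decay.
\end{remark}

The proof starts from a non-unitary operator. We damp $U_\omega$ to the right of a cut and amplify it to the left. An imaginary part of $\omega$ acts in the same way, so a determinant attached to this operator extends holomorphically to $\im\omega>0$. Its value at $i\infty$ is nonzero precisely when $\kappa_j<1$. Jensen's inequality, used as in M.~Herman's method~\cite{Herman}, then bounds the resolvent on average (Section~\ref{resolvent}).

A wave moving steadily to the right would grow before the cut and decay after it, which would give an approximate null vector. We turn this into an upper bound on the speed of propagation (Section~\ref{speed}). This step plays the role of Kotani theory~\cite{KS}, with convex duality in place of ergodicity.

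An interval of $N$ sites carries $lN$ states. If a particle cannot leave it within time $lN$, then the Cayley--Hamilton theorem and a lower bound on the determinant control the particle for much longer (Section~\ref{determinants}). This is a rigorous form of the Heisenberg time heuristic of~\cite{CIS}. It remains to remove double resonances by varying the frequency, an idea familiar from~\cite{BG} (Section~\ref{localization}).

\smallskip

Unless stated otherwise, $U=U_\omega$, the operator $W$ is a local unitary, and the constants $C,c>0$ depend only on $l,C_0,\rho$. Assumption~\eqref{assumption} will enter only through the quantities
$$\cost_j:=1+\log\frac1{1-\kappa_j}\in[1,\infty],\qquad \cost(\Lambda):=\frac1{|\Lambda|}\sum_{j\in\Lambda}\cost_j .$$

\section{An average bound on a resolvent with gain and loss}\label{resolvent}

\subsection{Preliminaries on local operators}

Let $h\colon\Z\to\R$ be $1$-Lipschitz and let $a\in\C$ with $|a|\le\rho/2$. The Schur test gives $\norm{e^{ah}U^{\pm1}e^{-ah}-U^{\pm1}}\le C|a|$. Hence
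\begin{equation}\label{weights}
\norm{e^{ah}U^te^{-ah}}\le e^{C|at|},\qquad \norm{[h,U^t]}\le C|t|\qquad(t\in\Z).
\end{equation}
In particular, for $t\ge1$ and $|k|\le t$,
\begin{equation}\label{ballistic}
\norm{U^k(m,n)}\le b_t(m-n):=\min\{1,e^{Ct-\rho|m-n|/2}\},
\end{equation}
and $\sum_d(1+d^2)\,b_t(d)\le Ct^3$.

Let $\Lambda\subset\Z$ be a finite interval, or one of the two half-lines at a cut $j$ with $\kappa_j<1$. The compression $S:=\Pi_\Lambda W\Pi_\Lambda$ has a polar decomposition $S=W_\Lambda|S|$ with $W_\Lambda$ unitary on $\ell^2(\Lambda,\C^l)$. Indeed, $S$ is a square matrix in the first case, and in the second $S$ and $S^*$ are bounded below. We fix such a $W_\Lambda$ and put $U_\Lambda:=e(\omega X)W_\Lambda$.

\begin{lemma}\label{truncation}
Let $d(n)$ be the distance from $n$ to the set of endpoints of $\Lambda$. The $(m,n)$ entries of $[\Pi_\Lambda,W]$ and of $(W-W_\Lambda)\Pi_\Lambda$ have norm at most $Ce^{-c(d(m)+d(n))}$.
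\end{lemma}

\begin{proof}
If exactly one of $m,n$ lies in $\Lambda$, then $|m-n|\ge d(m)+d(n)$. This handles the commutator and $\Pi_{\Lambda^c}W\Pi_\Lambda$. It remains to consider
$$S-W_\Lambda=W_\Lambda(|S|-1)=(|S^*|-1)W_\Lambda .$$
Since $0\le|S|\le1$, every $\psi$ supported in $\Lambda$ satisfies
$$\norm{(1-|S|)\psi}^2\le\ip{(1-S^*S)\psi}{\psi}=\norm{\Pi_{\Lambda^c}W\psi}^2 .$$
So column $n$ of $S-W_\Lambda$ has norm at most $Ce^{-\rho d(n)}$. Likewise row $m$ has norm at most $Ce^{-\rho d(m)}$. Take the geometric mean.
\end{proof}

\subsection{Statement and proof of the bound}

Let $\sigma_j:=P_j-Q_j$. For $0<s\le1$ and $(\xi,\omega)\in\T^2$ define
$$\Gamma_j(\xi,\omega):=e^{s\sigma_j}-e\big(\xi+\omega(X-j)\big)\,W .$$
We set $\Vert\Gamma_j^{-1}\Vert:=\infty$ when $\Gamma_j$ is not invertible.

\begin{proposition}\label{gain-loss}
For all $j\in\Z$ and $0<s\le1$,
$$\int_{\T^2}\log^+\big(s\,\Vert\Gamma_j(\xi,\omega)^{-1}\Vert\big)\,d\xi\,d\omega\le C\,\cost_j .$$
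\end{proposition}

\begin{proof}
We may assume that $j=0$ and $\kappa_0<1$, and we drop the index. Let $W':=W_{(-\infty,-1]}\oplus W_{[0,\infty)}$ and $\Theta:=(W')^{-1}W$. By Lemma~\ref{truncation}, $W'$ is local and the entries of $\Theta-1$ are bounded by $Ce^{-c(|m|+|n|)}$. Hence, with a smaller $c$,
$$\Theta-1=TBT,\qquad T:=e^{-c|X|},\qquad\norm{B}\le C .$$

Put $Z:=e^{-s\sigma}e(\xi+\omega X)$, so that $\Gamma=e^{s\sigma}(1-ZW)$. We have $ZW'=S_-\oplus S_+$ with $\norm{S_+}=\Vert S_-^{-1}\Vert=e^{-s}$. Therefore
\begin{equation}\label{R-series}
R:=(1-ZW')^{-1}ZW'=\Big(-\sum_{t\ge0}S_-^{-t}\Big)\oplus\Big(\sum_{t\ge1}S_+^t\Big).
\end{equation}
Note that $1-ZW=(1-ZW')(1-RTBT)$. The operator $Y:=BTRT$ is trace class, and whenever $1-Y$ is invertible,
$$(1-ZW)^{-1}=(1+R)+RT\,(1-Y)^{-1}\,BT(1+R).$$

By~\eqref{R-series}, $R=\sum_{t\in\Z}e(t\xi)R_t(\omega)$ with $\norm{R_t}\le e^{-s|t|}$. Thus $\norm{1+R}\le C/s$, and Plancherel's identity gives
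$$\int_\T\Big(\norm{RT}_{\rm HS}^2+\norm{T(1+R)}_{\rm HS}^2\Big)\,d\xi\le C/s .$$
Since $\norm{(1-Y)^{-1}}\ge1$, it is enough to show that $\int\log\norm{(1-Y)^{-1}}\le C\cost$. We use the inequality
\begin{equation}\label{cramer}
\norm{(1-Y)^{-1}}\,|\det(1-Y)|\le\det(1+|Y|),
\end{equation}
valid for trace class operators \cite[Chapter V, \S5]{GK}.

\smallskip

\emph{Upper bound.} Fix $\omega$ and a vector $u$ in the range of $P$. The function
$$F:=\ip{(1+2R)u}{u}=\ip{(1+S_+)(1-S_+)^{-1}u}{u}$$
is holomorphic in $e(\xi)$ on the closed unit disc, has nonnegative real part, and equals $\norm{u}^2$ at the origin. Since $|F|^{1/2}\le\sqrt2\,\re F^{1/2}$, we get $\int|F|^{1/2}d\xi\le\sqrt2\norm{u}$. (This is Kolmogorov's bound, used here in the spirit of~\cite{AM}.) On the range of $Q$ the same applies to $-(1+2R)$ as a function of $e(-\xi)$. By polarization, each scalar entry of $R$ satisfies $\int|R_{\mu\mu'}|^{1/2}d\xi\le C$. If $\delta_\mu$ runs over the standard basis, then
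$$\log\det(1+|Y|)\le\tr|Y|^{1/2}\le\sum_\mu\norm{Y\delta_\mu}^{1/2}\le C\sum_{\mu,\mu'}|(TRT)_{\mu\mu'}|^{1/2}.$$
Hence $\int\log\det(1+|Y|)\,d\xi\le C$.

\smallskip

\emph{Lower bound.} The substitution $(\xi,\omega)=(\xi'+\eta,2\eta)$ preserves the measure on $\T^2$. With $z:=e(\eta)$ it gives $e(\xi+n\omega)=e(\xi')z^{2n+1}$. So $S_+$ and $S_-^{-1}$ contain only positive powers of $z$. They extend to $|z|\le1$ with norm at most $e^{-s}$, holomorphically inside and strongly continuously up to the boundary, and they vanish at $z=0$. Defining $R(z)$ by the series in~\eqref{R-series}, we find that
$$\Delta(z):=\det(1-Y)=\det\big(1-R(z)(\Theta-1)\big)$$
is holomorphic in the disc and continuous on its closure.

Since $R(0)=-Q$, we have $\Delta(0)=\det(P+Q\Theta)$. This operator is block triangular, with diagonal blocks $1$ and $Q\Theta Q=|QWQ|$. Let $s_i\le\kappa$ be the singular values of $PWQ$, so that $\sum s_i^2\le C$. Then
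$$-\log\Delta(0)=\frac12\sum_i\log\frac1{1-s_i^2}\le\frac12\sum_is_i^2\Big(1+\log\frac1{1-s_i^2}\Big)\le C\cost .$$
Jensen's inequality gives $\int\log|\Delta|\,d\eta\ge-C\cost$ for every $\xi'$. Together with~\eqref{cramer} and the upper bound, this completes the proof.
\end{proof}

\section{An upper bound on the speed of propagation}\label{speed}

Let $\Lambda$ be an interval of $N$ sites and let $\Lambda^\circ$ be its middle third. We say that $\Lambda$ is \emph{slow with rate $a$} if
$$\norm{\one_{|X-n|\ge N/6}\,U^k\,\Pi_n}\le e^{-aN}\qquad\text{for all }n\in\Lambda^\circ,\ 0\le k\le lN .$$

\begin{proposition}\label{slow prop}
Let $\Lambda$ be an interval of $N\ge C$ sites. Outside a set of frequencies of measure at most
$$\frac{C\,\cost(\Lambda)}{\log\log\log N},$$
the interval $\Lambda$ is slow with rate $N^{-1/1000}$.
\end{proposition}

\subsection{Regular intervals}

\begin{lemma}\label{equidistribution}
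Let $K\ge1$, and let $f_j\colon\T^2\to\C$ be $K$-Lipschitz functions with $|f_j|\le1$, where $j$ runs over $L$ consecutive integers. Then
$$\int_\T\ \sup_{x\in\T}\Big|\sum_j\Big(f_j(x+j\omega,\omega)-\int_\T f_j(\xi,\omega)\,d\xi\Big)\Big|\,d\omega\le CKL^{7/8}.$$
\end{lemma}

\begin{proof}
Split $\T$ into $D:=\lceil L^{1/4}\rceil$ equal arcs. For $\omega$ in a given arc, freeze the second argument of $f_j$ at a point of that arc, and replace $f_j$ by its Fej\'er mean of order $D$ in the first argument. The total error is at most $CKLD^{-1/2}$. What remains is bounded, for every $x$, by
$$\sum_{0<|k|\le D}\Big|\sum_jc_{jk}\,e(kj\omega)\Big|,\qquad|c_{jk}|\le1 .$$
Each inner sum has norm at most $L^{1/2}$ in $L^2(\T)$, so the integral of its modulus over the arc is at most $(L/D)^{1/2}$. Summing over $k$ and over the arcs gives $2D^{3/2}L^{1/2}$.
\end{proof}

For $0<s\le1$ define
$$\nu_j(\xi,\omega):=\inf_{\norm{\varphi}=1}\Big(\norm{\Gamma_j(\xi,\omega)\varphi}+s^3\norm{(X-j)\varphi}\Big).$$
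Then $\Vert\Gamma_j^{-1}\Vert^{-1}\le\nu_j<4$. Only vectors with $\norm{(X-j)\varphi}\le4s^{-3}$ matter in the infimum, and for these $\norm{(X-j)W\varphi}\le Cs^{-3}$. Hence $\nu_j$ is $Cs^{-3}$-Lipschitz. For $M\ge4$, Proposition~\ref{gain-loss} gives
\begin{equation}\label{bad measure}
\meas\{(\xi,\omega)\colon\nu_j(\xi,\omega)\le2s/M\}\le C\,\cost_j/\log M .
\end{equation}

Fix $\omega$, and note that $\Gamma_j(x+j\omega,\omega)=e^{s\sigma_j}-e(x)U$. We call a site $j$ \emph{good} for the phase $x$ if $\nu_j(x+j\omega,\omega)>s/M$. An interval is \emph{$(s,M)$-regular} if, for every $x\in\T$, at least half of its sites are good.

\begin{lemma}\label{regular lemma}
For an interval $\Lambda$ of $L$ sites,
$$\meas\{\omega\colon\Lambda\text{ is not $(s,M)$-regular}\}\le C\Big(\frac{\cost(\Lambda)}{\log M}+Ms^{-4}L^{-1/8}\Big).$$
\end{lemma}

\begin{proof}
Let $f_j:=\min\{1,(2-M\nu_j/s)_+\}$. These functions are $CMs^{-4}$-Lipschitz, and their integrals are bounded by~\eqref{bad measure}. If $\Lambda$ is not regular, then $\sum_jf_j(x+j\omega,\omega)>L/2$ for some $x$. Apply Lemma~\ref{equidistribution} and Markov's inequality.
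\end{proof}

\subsection{Currents through regular intervals}

Given a bounded real sequence $w=(w_k)$, choose $\tau\colon\Z\to\R$ with $\tau(k)-\tau(k-1)=w_k$ and put
$$J_t(w):=\frac{U^{-t}\tau U^t-\tau}{t}=\frac1t\sum_{k=0}^{t-1}U^{-k}J_1(w)U^k .$$
This operator is self-adjoint, linear in $w$, and has norm at most $C\norm{w}_\infty$. One may think of $w_k$ as the time needed to cross the cut $k$.

The \emph{current} of a vector $\psi$ through that cut is
$$I_\psi(k):=\norm{P_kU\psi}^2-\norm{P_k\psi}^2=\ip{W^{-1}[P_k,W]\psi}{\psi}.$$
Locality of $W$ gives
\begin{equation}\label{current}
|I_\psi(k)|\le C\sum_ne^{-c|n-k|}|\psi_n|^2,\qquad\ip{J_1(w)\psi}{\psi}=\sum_kw_k\,I_\psi(k).
\end{equation}
Since $I_\psi(k)-I_\psi(k+1)=|[U\psi]_k|^2-|\psi_k|^2$, for every $x$ we also have
\begin{equation}\label{variation}
\sum_k|I_\psi(k+1)-I_\psi(k)|\le2\norm{\psi}\norm{e(x)U\psi-\psi}.
\end{equation}

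The next lemma says that a nearly stationary wave along which $\tau$ advances at unit speed carries little current through regular intervals.

\begin{lemma}\label{current lemma}
Suppose that $0<w_-\le w_k\le w_+$ for all $k$. Let $\reg$ be a union of disjoint $(s,M)$-regular intervals of length $L$. Then for all $t\ge1$, $x\in\T$ and $\psi\in\ell^2(\Z,\C^l)$,
\begin{multline*}
\sum_{k\in\reg}|I_\psi(k)|\le CM^2\Big(\norm{(J_t(w)-1)\psi}^2+t^6s\norm{\psi}^2\\
+Ls^{-2}\norm{\psi}\norm{e(x)U\psi-\psi}\Big),
\end{multline*}
where $C$ also depends on $w_\pm$.
\end{lemma}

\begin{proof}
Write $U$ for $e(x)U$, which changes neither $J_t=J_t(w)$ nor $I=I_\psi$. Let $\norm{\psi}=1$ and $\epsilon:=\norm{U\psi-\psi}\le2$. The left side is at most $C$ by~\eqref{current}, so we may assume that $s$ is small. Define
$$g_j(n):=e^{-s|\tau(n)-\tau(j)|},\qquad h_j:=-s\,\sigma_j\,g_j,\qquad\tilde g_j:=\frac1t\sum_{k=1}^tU^{-k}g_jU^k .$$
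We will test $e^{s\sigma_j}-U$ on the vectors $\tilde g_j\psi$.

Let $|\cdot|_2$ be the $\ell^2$ norm in the index $j$. For each $n$ we have $|g_j(n)|_2\le Cs^{-1/2}$, $|h_j(n)|_2\le Cs^{1/2}$ and
$$|h_j(n+1)-h_j(n)|_2+|g_j(n+1)-g_j(n)-w_{n+1}h_j(n)|_2\le Cs .$$
Telescoping, with $d:=|m-n|$,
\begin{gather*}
|g_j(m)-g_j(n)|_2\le Cd\,s^{1/2},\qquad|h_j(m)-h_j(n)|_2\le Cd\,s,\\
|g_j(m)-g_j(n)-h_j(m)(\tau(m)-\tau(n))|_2\le Cd^2s .
\end{gather*}

For a family of operators, write $B_j=O(r)$ if $\sum_j\norm{B_ju}^2\le Cr^2\norm{u}^2$ for all $u$. Thus $g_j,\tilde g_j=O(s^{-1/2})$ and $h_j=O(s^{1/2})$. If $|B_j(m,n)|_2\le b(m-n)$, then $B_j=O(\sum_db(d))$ by the inequalities of Minkowski and Young. So~\eqref{ballistic} gives, for $1\le k\le t$,
$$[g_j,U^k]=O(t^3s^{1/2}),\quad[h_j,U^t]=O(t^3s),\quad[g_j,U^t]=h_j[\tau,U^t]+O(t^3s).$$
As $[\tau,U^t]=tU^tJ_t$, it follows that $\tilde g_j=g_j+O(t^3s^{1/2})$ and
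\begin{align*}
\tilde g_j-U\tilde g_jU^{-1}&=t^{-1}U^{-t}[g_j,U^t]=h_jJ_t+O(t^3s),\\
(e^{s\sigma_j}-1)\,\tilde g_j&=-h_j+O(t^3s).
\end{align*}
Adding these,
$$(e^{s\sigma_j}-U)\,\tilde g_j=h_j(J_t-1)+U\tilde g_j(U^{-1}-1)+O(t^3s).$$
Moreover $(X-j)\tilde g_j=O(ts^{-3/2})$ by~\eqref{weights}. If $j$ is good, then
$$s\norm{\tilde g_j\psi}\le M\big(\norm{(e^{s\sigma_j}-U)\tilde g_j\psi}+s^3\norm{(X-j)\tilde g_j\psi}\big).$$
We square, sum over the good sites and divide by $s$ to obtain
\begin{equation}\label{good sum}
s\sum_{j\text{ good}}\norm{g_j\psi}^2\le CM^2\big(\norm{(J_t-1)\psi}^2+t^6s+s^{-2}\epsilon^2\big).
\end{equation}

Let $r:=\lceil1/s\rceil$. Since $g_j(n)\ge e^{-sw_+|n-j|}$ and $s$ is small, \eqref{current} implies $\sum_{j\le k<j+r}|I(k)|\le C\norm{g_j\psi}^2$. Therefore
$$|I(j)|\le Cs\norm{g_j\psi}^2+\sum_{j\le k<j+r}|I(k+1)-I(k)| .$$
On a regular interval, the sum of $|I|$ is at most twice its sum over the good sites, plus $L$ times the variation of $I$ there. By~\eqref{variation},
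$$\sum_{k\in\reg}|I(k)|\le Cs\sum_{j\text{ good}}\norm{g_j\psi}^2+4r\epsilon+2L\epsilon ,$$
and the lemma follows from~\eqref{good sum}.
\end{proof}

We will apply Lemma~\ref{current lemma} to the vectors
\begin{equation}\label{packets}
\psi_x:=\frac1{\sqrt{t'}}\sum_{k=0}^{t'-1}e(kx)\,U^ku ,
\end{equation}
where $u\in\ell^2(\Z,\C^l)$ and $t'\gg t$. By Plancherel's identity and telescoping,
\begin{equation}\label{packet identities}
\begin{gathered}
\int\norm{\psi_x}^2dx=\norm{u}^2,\qquad\int\ip{J_1(w)\psi_x}{\psi_x}\,dx=\ip{J_{t'}(w)u}{u},\\
\norm{e(x)U\psi_x-\psi_x}\le2\norm{u}/\sqrt{t'} .
\end{gathered}
\end{equation}
Since $J_t$ is an average of $t$ conjugates of $J_1$, these also give
\begin{equation}\label{packet comparison}
\Big|\int\ip{J_t(w)\psi_x}{\psi_x}\,dx-\ip{J_{t'}(w)u}{u}\Big|\le\frac{Ct}{\sqrt{t'}}\norm{w}_\infty\norm{u}^2 .
\end{equation}

\subsection{Proof of the upper bound}

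Put $A:=24\,l$. For an interval $\Lambda$ of $N\ge C$ sites, let $\dfc(w):=\sum_{k\in\Lambda}(A-w_k)$.

\begin{lemma}\label{clock lemma}
Suppose that $0\le w_k\le A$ for all $k$, that $\dfc(w)\le N$, and that $\pm J_t(w)\le1$ for one choice of sign. Then, with the same sign,
$$\norm{\one_{\pm(X-n)\ge N/6}\,U^k\,\Pi_n}\le Ce^{-cN/t}\qquad(n\in\Lambda^\circ,\ 0\le k\le lN).$$
\end{lemma}

\begin{proof}
Take the plus sign; the other case is symmetric. By~\eqref{weights} and Cauchy's estimates, for $|a|\le c/t$,
$$\norm{U^{-t}e^{a\tau}U^te^{-a\tau}-1-atJ_t(w)}\le C|a|^2t^2 .$$
Choose $a=c/t$ with $c$ small. Then $0\le1+atJ_t(w)\le1+at$, so $\norm{e^{a\tau}U^te^{-a\tau}}\le e^{2at}$. Hence $\norm{e^{a\tau}U^ke^{-a\tau}}\le Ce^{2ak}$ for all $k\ge0$. Finally, if $m\ge n+N/6$ and $k\le lN$, then
$$\tau(m)-\tau(n)-2k\ge AN/6-N-2lN\ge N .\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{slow prop}]
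We will find, outside a set of the stated measure, a time $t\le N^{1/2000}$ and a sequence $w$ as in Lemma~\ref{clock lemma} with the plus sign. The same statement for the operator reflected by $n\mapsto-n$ and the interval $1-\Lambda$ supplies the minus sign. The proposition then follows.

Fix $w_-\in(0,1]$ so small that the constant sequence $w_-$ has $\norm{J_1(w_-)}\le1/2$. Let $\mathcal W$ be the compact convex set of sequences with $w_-\le w_k\le A$ on $\Lambda$ and $w_k=w_-$ elsewhere. Define
$$m_t:=\min\{\dfc(w)\colon w\in\mathcal W,\ J_t(w)\le1\}\in[0,AN].$$
If $t$ divides $t'$, then $J_{t'}$ is an average of conjugates of $J_t$, so $m_{t'}\le m_t$.

\smallskip

\emph{Choice of scales.} Let $t_i:=2^{512^i}$, and let $q$ be the largest integer with $t_{2q}\le N^{1/2000}$. Then $q\asymp\log\log N$. For $q\le i<2q$ put
$$M:=q^{1/4},\qquad s_i:=t_i^{-7},\qquad L_i:=t_i^{240}.$$
Tile all but fewer than $L_i$ sites of $\Lambda$ by intervals of length $L_i$, and let $\reg_i$ be the union of the $(s_i,M)$-regular tiles. Since $Ms_i^{-4}L_i^{-1/8}\le1/t_i\le1/q$, Lemma~\ref{regular lemma} gives
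$$\int_\T|\Lambda\setminus\reg_i|\,d\omega\le\frac{CN\cost(\Lambda)}{\log q}.$$
Thus, outside a set of measure at most $C\cost(\Lambda)/\log q$,
$$\sum_{q\le i<2q}|\Lambda\setminus\reg_i|\le\frac{qN}{8A}.$$

Fix such an $\omega$, and suppose for a contradiction that $m_{t_{2q}}>N$. Each of the inequalities
$$|\Lambda\setminus\reg_i|\le\frac N{2A},\qquad m_{t_i}-m_{t_{i+1}}\le\frac{4AN}q$$
fails for at most $q/4$ indices. Choose $i$ for which both hold. Write $t,s,L,\reg$ for the corresponding objects and $t':=t_{i+1}=t^{512}$. Let $w^*$ attain $m_t$. Note that $m_{t'}>N$.

\smallskip

\emph{Duality.} As $\varrho$ ranges over the nonnegative operators of finite rank,
$$m_{t'}=\min_{w\in\mathcal W}\ \sup_\varrho\ \big[\dfc(w)+\tr\varrho\,(J_{t'}(w)-1)\big].$$
The bracket is continuous and affine in each variable, both sets are convex, and $\mathcal W$ is compact. By the minimax theorem~\cite{Sion} the two operations can be exchanged. So there is one $\varrho$ such that
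$$\dfc(w)+\tr\varrho\,(J_{t'}(w)-1)\ge m_{t'}-1\qquad\text{for all }w\in\mathcal W .$$
We use this with $w=w_-$, with $w=w_-+(A-w_-)\one_\reg$, whose deficit is at most $N/2$, and with $w=w^*$. Since $J_{t'}(w_-)\le1/2$, we obtain in turn
\begin{equation}\label{three bounds}
\tr\varrho\le2AN,\quad\ \tr\varrho\,J_{t'}(\one_\reg)\ge\frac N{4A},\quad\ \tr\varrho\,(1-J_{t'}(w^*))\le\frac{5AN}q .
\end{equation}

\smallskip

\emph{Conclusion.} Write $\varrho$ as a finite sum of operators $\ip{\cdot}{u}u$. For each $u$, apply Lemma~\ref{current lemma} with $w=w^*$ to the vectors~\eqref{packets}. Since $0\le1-J_t(w^*)\le C$,
$$\norm{(J_t(w^*)-1)\psi_x}^2\le C\ip{(1-J_t(w^*))\psi_x}{\psi_x}.$$
Integrate in $x$ and sum over $u$. By \eqref{current}, \eqref{packet identities} and~\eqref{packet comparison},
$$\tr\varrho\,J_{t'}(\one_\reg)\le CM^2\Big(\tr\varrho\,(1-J_{t'}(w^*))+\Big(t^6s+\frac{t+Ls^{-2}}{\sqrt{t'}}\Big)\tr\varrho\Big).$$
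The coefficient of $\tr\varrho$ inside the bracket is at most $3/t\le3/q$. So~\eqref{three bounds} gives $N/(4A)\le CM^2N/q=CNq^{-1/2}$, which is false for large $N$. Hence $m_{t_{2q}}\le N$, as required.
\end{proof}

\section{A lower bound on finite volume determinants}\label{determinants}

Let $\Lambda$ be an interval of $N\ge C$ sites. Denote by $\Sigma_\Lambda$ the spectrum of $U_\Lambda$, and put
$$\chi_\Lambda(z):=\det(z-U_\Lambda),\qquad p_t:=\tr U_\Lambda^t .$$
For $0<\epsilon\le1/2$, we call $\Lambda$ \emph{$\epsilon$-balanced} if $\sum_{t\ge1}(1-\epsilon)^t|p_t|\le\epsilon N$.

\begin{proposition}\label{determinant prop}
\begin{enumerate}[(i)]
\item If $\Lambda$ is $\epsilon$-balanced, then for $|z|=1$,
$$-C\epsilon N\,\log\frac3{\dist(z,\Sigma_\Lambda)}\le\log|\chi_\Lambda(z)|\le C\epsilon N .$$
\item Outside a set of frequencies of measure at most $CN^{-1/40}$, the interval $\Lambda$ is $N^{-1/40}$-balanced.
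\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $r:=1-\epsilon$, and let $\zeta$ run over the $lN$ eigenvalues of $\bar zU_\Lambda$. Expanding in powers of $r$ gives
$$\Big|\sum_\zeta\log|1-r\zeta|\Big|\le\epsilon N,\qquad\sum_\zeta\frac{1-r^2}{|1-r\zeta|^2}\le lN+2\epsilon N .$$
We have $|1-r\zeta|^2=\epsilon^2+r|1-\zeta|^2$. Hence, with $y:=\epsilon^2/|1-\zeta|^2$,
$$\log|1-r\zeta|-\tfrac12\log(1+y)\le\log|1-\zeta|\le\log|1-r\zeta|+\epsilon .$$
Furthermore,
$$\log(1+y)\le\big(1+\log(1+y)\big)\frac y{1+y}\le C\log\frac3{\dist(z,\Sigma_\Lambda)}\cdot\frac{\epsilon\,(1-r^2)}{|1-r\zeta|^2}.$$
Summing over $\zeta$ proves both bounds.

(ii) By Lemma~\ref{truncation}, $(U-U_\Lambda)\Pi_\Lambda$ has trace norm at most $C$. Telescoping,
\begin{equation}\label{traces}
\Big|p_t-\sum_{n\in\Lambda}\tr U^t(n,n)\Big|\le Ct .
\end{equation}
Now $\tr U^t(n,n)=f_n(n\omega,\omega)$, where
$$f_n(\xi,\omega):=e(t\xi)\,\tr\big(e(\omega(X-n))W\big)^t(n,n).$$
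This function is bounded by $l$ and has mean zero in $\xi$. It is $Ct^2$-Lipschitz, because $\norm{(X-n)U^k\Pi_n}\le Ck$. Lemma~\ref{equidistribution} gives $\int|p_t|\,d\omega\le Ct^2N^{7/8}$. With $\epsilon=N^{-1/40}$, Markov's inequality bounds the exceptional measure by $C\epsilon^{-4}N^{-1/8}=CN^{-1/40}$.
\end{proof}

\begin{lemma}\label{CH lemma}
If $\Lambda$ is $\epsilon$-balanced and slow with rate $a$, then
$$\norm{\Pi_{\Lambda^\circ}\chi_\Lambda(U)}=\norm{\chi_\Lambda(U)\Pi_{\Lambda^\circ}}\le CN^3e^{C\epsilon N}\big(e^{-aN}+e^{-cN}\big).$$
\end{lemma}

\begin{proof}
The equality holds because $\chi_\Lambda(U)$ is normal. Let $n\in\Lambda^\circ$ and $0\le k\le lN$. Up to an error $e^{-aN}$, the range of $U^k\Pi_n$ lies inside $\Lambda$ and at distance at least $N/7$ from its endpoints. By Lemma~\ref{truncation},
$$\norm{(\Pi_\Lambda U-U_\Lambda\Pi_\Lambda)U^k\Pi_n}\le C(e^{-aN}+e^{-cN}).$$
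Telescoping gives $\norm{(U^k-U_\Lambda^k)\Pi_n}\le CN(e^{-aN}+e^{-cN})$. The polynomial $\chi_\Lambda$ has degree $lN$, and its coefficients are at most $e^{C\epsilon N}$ by Proposition~\ref{determinant prop}. Since $\chi_\Lambda(U_\Lambda)=0$, the claim follows by summing over $k$ and $n$.
\end{proof}

\begin{lemma}\label{separation lemma}
If $\Lambda,\Lambda'$ are disjoint intervals in $[-D,D]$, where $D\ge1$, then
$$\meas\{\omega\colon\dist(\Sigma_\Lambda,\Sigma_{\Lambda'})\le\eta\}\le CD^3\eta .$$
\end{lemma}

\begin{proof}
An analytic one-parameter family of unitary matrices has analytic eigenvalues and eigenvectors \cite[Chapter II]{Kato}. Write an eigenvalue of $U_\Lambda$ as $e(\vartheta(\omega))$, $0\le\omega\le1$, with unit eigenvector $u$. Then $d\vartheta/d\omega=\ip{Xu}{u}$ lies in the convex hull of $\Lambda$. So the difference between an eigenphase of $U_\Lambda$ and one of $U_{\Lambda'}$ is monotone, with speed between $1$ and $2D$. It is within $\eta$ of an integer on a set of measure at most $CD\eta$. There are at most $CD^2$ such differences.
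\end{proof}

\section{Spectral projection estimates and the proof of localization}\label{localization}

\subsection{Proof of Theorem~\ref{thm-main}}

Call an interval $\Lambda$ of $N$ sites a \emph{barrier} if it is $N^{-1/40}$-balanced and slow with rate $N^{-1/1000}$. For a large barrier, Lemma~\ref{CH lemma} gives $\norm{\chi_\Lambda(U)\Pi_{\Lambda^\circ}}\le\exp(-\frac12N^{0.999})$. By Proposition~\ref{determinant prop}, $|\chi_\Lambda(z)|\ge\exp(-CN^{0.985})$ at all points of the circle with $\dist(z,\Sigma_\Lambda)\ge\exp(-N^{0.01})$. Hence
\begin{equation}\label{barrier}
\norm{\one_{\{\dist(\cdot,\Sigma_\Lambda)\ge\eta\}}(U)\,\Pi_{\Lambda^\circ}}\le e^{-\sqrt N}\qquad\text{if }\eta\ge e^{-N^{0.01}}.
\end{equation}

Define $N_i$ by $\log_2\log_2\log_2N_i=2^i$, and let $\Lambda_i^\pm:=\pm[N_i,2N_i)$. The only consequence of~\eqref{assumption} that we use is
\begin{equation}\label{summability}
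\sum_i2^{-i}\big(\cost(\Lambda_i^+)+\cost(\Lambda_i^-)\big)<\infty .
\end{equation}
By Propositions~\ref{slow prop} and~\ref{determinant prop} and the Borel--Cantelli lemma, for almost every $\omega$ the intervals $\Lambda_i^\pm$ are barriers for all large $i$.

These barriers are very sparse. However, $\log_2\log_2N_{i+2}=(\log_2\log_2N_i)^4$, so
\begin{equation}\label{scales}
\log N_{i+2}=N_i^{o(1)} .
\end{equation}

Consider the intervals
$$\Omega_i:=[-\tfrac32N_i,\tfrac32N_i],\qquad\Omega_i^\pm:=\pm[\tfrac32N_{i+1},\tfrac32N_{i+2}].$$
Each endpoint of each of them is the center of a barrier. Put $\eta:=N_{i+2}^{-4}$. For $\Omega\in\{\Omega_i,\Omega_i^+,\Omega_i^-\}$, let $\mathcal S(\Omega)$ be the open $\eta$-neigh\-bor\-hood of the union of $\Sigma_\Omega$ and the spectra of the two barriers at its ends. Let $F_\Omega$ be the spectral projection of $U$ onto the complement of $\mathcal S(\Omega)$.

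We claim that for large $i$,
\begin{equation}\label{region}
\norm{F_\Omega\Pi_\Omega}\le CN_{i+2}^5\,e^{-\sqrt{N_i}} .
\end{equation}
Indeed, if $u$ is a unit eigenvector of $U_\Omega$ with eigenvalue $\zeta$, then
$$\eta\norm{F_\Omega u}\le\norm{F_\Omega(U-\zeta)u}=\norm{F_\Omega(U-U_\Omega)u}.$$
By Lemma~\ref{truncation}, the part of $(U-U_\Omega)u$ outside the middle thirds of the two barriers has norm at most $Ce^{-cN_i}$. To the remaining part we apply~\eqref{barrier}, which is allowed by~\eqref{scales}. Thus $\norm{F_\Omega u}\le C\eta^{-1}e^{-\sqrt{N_i}}$. Summing over an orthonormal eigenbasis of $U_\Omega$ proves~\eqref{region}.

The three intervals that define $\mathcal S(\Omega_i)$ are disjoint from those that define $\mathcal S(\Omega_i^\pm)$. By Lemma~\ref{separation lemma}, $\mathcal S(\Omega_i)$ meets $\mathcal S(\Omega_i^\pm)$ only for $\omega$ in a set of measure at most $C/N_{i+2}$. So for almost every $\omega$ these sets are disjoint for all large $i$. Split a Borel function $f$ with $|f|\le1$ into its parts on and off $\mathcal S(\Omega_i)$. This gives
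$$\big\Vert\Pi_{\Omega_i^\pm}f(U)\Pi_{\Omega_i}\big\Vert\le\big\Vert\Pi_{\Omega_i^\pm}F_{\Omega_i^\pm}\big\Vert+\big\Vert F_{\Omega_i}\Pi_{\Omega_i}\big\Vert\le C_p\,N_{i+2}^{-p}$$
for every $p$, by~\eqref{region} and~\eqref{scales}. A given site $m$ lies in $\Omega_i$ for all large $i$. Every site $n$ with $|n|$ large lies in some $\Omega_i^\pm$, and then $|n|\le2N_{i+2}$. This proves the theorem. \qed

\subsection{Proof of Theorem~\ref{thm-rotor}}

Here $W=e(\alpha X^2)e^{-iV}$, and constants may depend on $V$, $\alpha$ and $\omega$. The operator $W$ is local because $V$ is analytic, and $\kappa_j$ does not depend on $j$. A scalar Toeplitz operator whose symbol is continuous, does not vanish and has winding number zero is invertible \cite[Chapter 2]{BS}. So $P_0WP_0$ and $Q_0WQ_0$ are bounded below, which by unitarity means that $\kappa_0<1$. The first statement of (a) now follows from Theorem~\ref{thm-main}.

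\smallskip

\emph{Proof of (b).} Translating by $j$ shows that
$$\nu_j(x+j\omega,\omega)=\nu_0(x+j\omega+j^2\alpha,\ \omega+2j\alpha).$$
The argument on the right is the $j$-th iterate of $(x,\omega)$ under the skew-shift $(x,\omega)\mapsto(x+\omega+\alpha,\omega+2\alpha)$. For irrational $\alpha$, Lebesgue measure is its only invariant probability measure~\cite{Furstenberg}. By~\eqref{bad measure}, we can fix $M$ so that the open set $\{\nu_0>s/M\}$ has measure greater than $1/2$ for every $s\in(0,1]$. By unique ergodicity, for each $s$ there is $L$ such that all intervals of length $L$ are $(s,M)$-regular. We may therefore take $\reg=\Z$ in Lemma~\ref{current lemma}.

Let $J_t:=(U^{-t}XU^t-X)/t$, and let $v_t$ be the top of its spectrum. The sequence $tv_t$ is subadditive, so $v_t\to v:=\inf v_t$. Suppose that $v>0$. For $t'\ge1$ choose a unit vector $u$ with $\ip{J_{t'}u}{u}\ge v-1/t'$, and define $\psi_x$ by~\eqref{packets}. Since $0\le v_t-J_t\le C$, we get from~\eqref{packet comparison}
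\begin{align*}
\int\norm{(J_t-v)\psi_x}^2dx&\le2(v_t-v)^2+C\int\ip{(v_t-J_t)\psi_x}{\psi_x}\,dx\\
&\le C\big(v_t-v+t/\sqrt{t'}\big).
\end{align*}
Apply Lemma~\ref{current lemma} with $w\equiv1/v$ and integrate in $x$. This gives
$$v-\frac1{t'}\le C_v\,M^2\Big(v_t-v+t^6s+\frac{t+Ls^{-2}}{\sqrt{t'}}\Big).$$
Letting $t'\to\infty$, then $s\to0$, then $t\to\infty$, we reach a contradiction. So $v\le0$. The reflection $n\mapsto-n$ gives the same conclusion for $-J_t$, and thus $\norm{J_t}\to0$.

The last assertion follows by a standard argument. If $U$ had absolutely continuous spectrum, some unit vector $u$ would have a spectral density bounded by some $K<\infty$. Then $\sum_t|\ip{U^tu}{\delta_n}|^2\le K$ for all $n$, so for every $\epsilon>0$
$$\frac1T\sum_{0\le t<T}\norm{\one_{|X|\le\epsilon T}U^tu}^2\le K\,\frac{2\epsilon T+1}T .$$
Since $\norm{J_t}\to0$, the left side tends to $1$, as one sees by approximating $u$ by finitely supported vectors. This is impossible for $\epsilon<1/(2K)$.

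\smallskip

\emph{End of the proof of (a).} Let $\alpha$ be irrational. By (b), Lemma~\ref{clock lemma} applies with $w\equiv A$, both signs and one fixed $t$. So there is $a>0$ such that all long intervals are slow with rate $a$.

For $N$ a power of $2$, let $\Lambda:=[-\frac32N,\frac32N)$. Let $\Lambda'$ range over the intervals $[(k-1)N,(k+2)N)$ with $4\le|k|\le8$. They are disjoint from $\Lambda$, and their middle thirds cover the sites $4N\le|n|<8N$. We apply Proposition~\ref{determinant prop}, Lemma~\ref{separation lemma} and the Borel--Cantelli lemma. For almost every $\omega$ and all large $N$, all these intervals are $(3N)^{-1/40}$-balanced and $\dist(\Sigma_\Lambda,\Sigma_{\Lambda'})>N^{-4}$. Hence
$$\max\{|\chi_\Lambda(z)|,|\chi_{\Lambda'}(z)|\}\ge e^{-o(N)}\qquad(|z|=1).$$
Any $f$ with $|f|\le1$ can then be written as $f_1\chi_\Lambda+\chi_{\Lambda'}f_2$ with $|f_1|,|f_2|\le e^{o(N)}$. Lemma~\ref{CH lemma} gives $|f(U)(n,m)|\le e^{-cN}$ for $|m|<N/2$ and $4N\le|n|<8N$. This is exponential localization.

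\smallskip

\emph{Proof of (c).} We estimate the resolvent at distance $1/t$ from the spectrum, in the manner of~\cite{DT}. For Diophantine $\alpha$, Weyl's inequality provides $\delta>0$ such that
\begin{equation}\label{weyl}
\Big|\sum_{n\in\Lambda}e(k\alpha n^2+\theta n)\Big|\le C|k|^C|\Lambda|^{1-\delta}
\end{equation}
for all intervals $\Lambda$, all $\theta\in\R$ and all integers $k\ne0$. We have
$$U^t(n,n)=e\big(t(\alpha n^2+\omega n)\big)\,u_t(\omega+2\alpha n),\qquad u_t(y):=U_{\alpha,y}^t(0,0).$$
The function $u_t$ is $Ct^2$-Lipschitz, so its Fourier coefficients have $\ell^1$ norm at most $Ct^2$. By~\eqref{traces} and~\eqref{weyl}, $|p_t|\le Ct^CN^{1-\delta}$ for every interval of $N$ sites. So there is $\delta'>0$ such that every long interval is $N^{-\delta'}$-balanced. As above, it is also slow with a fixed rate. Thus, for $|\zeta|=1$,
\begin{equation}\label{all intervals}
\norm{\Pi_{\Lambda^\circ}\chi_\Lambda(U)}\le e^{-cN},\qquad|\chi_\Lambda(\zeta)|\ge e^{-o(N)}\ \text{ if }\dist(\zeta,\Sigma_\Lambda)\ge N^{-2}.
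\end{equation}

In defining $W_\Lambda$, use the same polar factor of the $N\times N$ section of $e^{-iV}$ for all intervals of length $N$. Let $\Sigma(y)$ be the resulting spectrum for $[0,N)$ at frequency $y$. Then
$$\Sigma_{[j,j+N)}=e(j\omega+j^2\alpha)\,\Sigma(\omega+2j\alpha).$$
Given $\zeta$, there is $\xi$ with $\dist(\zeta,e(\xi)\Sigma(0))\ge1/N$, and the eigenphases are $N$-Lipschitz in $y$. So $\dist(\zeta,\Sigma_{[j,j+N)})\ge N^{-2}$ whenever $(j\omega+j^2\alpha,\omega+2j\alpha)$ lies in a certain square of side $cN^{-2}$. By~\eqref{weyl}, the Diophantine condition and the Erd\H os--Tur\'an--Koksma inequality, any $R$ consecutive points of this sequence have discrepancy at most $CR^{-c}$. Hence there is $C_1$ such that each of $\pm[N^2,N^{C_1}]$ contains an interval $\Lambda_\pm$ of $N$ sites with $\dist(\zeta,\Sigma_{\Lambda_\pm})\ge N^{-2}$.

Now let $z:=(1+1/t)\zeta$ and $\psi:=(U-z)^{-1}\delta_0$, so that $\norm{\psi}\le t$. For $\chi=\chi_{\Lambda_\pm}$ we have $|\chi(z)|\ge|\chi(\zeta)|$ and
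$$\chi(z)\,\psi=\chi(U)\psi-g(U)\delta_0,\qquad g(y):=\frac{\chi(y)-\chi(z)}{y-z}.$$
The polynomial $g$ has degree less than $N$ and coefficients at most $e^{CN}$. By~\eqref{ballistic}, the part of $g(U)\delta_0$ in $|n|\ge N^2$ has norm at most $e^{-cN^2}$. With~\eqref{all intervals} this gives $\Vert\Pi_{\Lambda_\pm^\circ}\psi\Vert\le te^{-cN}$.

Let $\Omega$ be the interval between the centers of $\Lambda_-$ and $\Lambda_+$. Then $(U-z)\Pi_{\Omega^c}\psi=[\Pi_\Omega,U]\psi$, which has norm at most $Cte^{-cN}$ by Lemma~\ref{truncation}. Hence $\norm{\Pi_{\Omega^c}\psi}\le Ct^2e^{-cN}$. Cauchy's formula on the circle $|z|=1+1/t$ yields
$$\big\Vert\one_{|X|>N^{C_1}}U^t\delta_0\big\Vert\le Ct^2e^{-cN}.$$
Take $N=\lceil C_p\log t\rceil$, so that the right side is at most $t^{-p}$. Using~\eqref{ballistic} for the sites $|n|\ge Ct$, we obtain (c). \qed

\subsection{Proof of Theorem~\ref{thm-jacobi}}

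We use the Cayley transform of~\cite{FGP} together with spectral averaging. Replacing $H$ by $-H$, we may assume that $\lambda>0$. Constants now depend on $\lambda$ and $H_0$. Put
$$G_E:=(H_0-E+i\lambda)^{-1},\qquad K_E:=2i\lambda G_E-1,\qquad U_E:=e(\omega X)\,e(\Phi)K_E ,$$
where $e(\Phi):=\bigoplus_ne^{2\pi i\Phi_n}$. For real $E$ the operator $K_E$ is unitary, and it is local by the Combes--Thomas estimate. So $U_E$ has the form~\eqref{U-op}, with $\kappa_j=\norm{[P_j,K_E]}$.

We first verify~\eqref{summability} for almost every $E$. In the strip $|\im E|\le\lambda/2$, the operators $K_E^{\pm1}$ are holomorphic, and the resolvent identity gives $\norm{[P_j,K_E^{\pm1}]}_{\rm HS}\le C(1+|E|)^{-2}$. Hence the holomorphic functions
$$d_j(E):=\det\big(1-Q_jK_E^{-1}P_jK_EQ_j\big)$$
are uniformly bounded in the strip, and $|d_j(E_0)|\ge1/2$ for all $j$ at a fixed large real $E_0$. By Jensen's formula and Harnack's inequality, the functions $\log|d_j|$ are bounded in $L^1$ of any compact real interval, uniformly in $j$. For real $E$ we have $0\le d_j(E)\le1-\norm{P_jK_EQ_j}^2$. The same argument applies with $P_j$ and $Q_j$ exchanged. Thus the functions $E\mapsto\cost_j$ are locally bounded in $L^1$, uniformly in $j$, and~\eqref{summability} holds for almost every $E$.

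By the RAGE theorem, the set of $(E,\omega)$ for which $U_E$ has pure point spectrum is Borel. So the proof of Theorem~\ref{thm-main} and Fubini's theorem show that, for almost every $\omega$, the operator $U_E$ has pure point spectrum for almost every $E$. Fix such an $\omega$.

Let $H:=H(x,\omega)$ and $D:=e(x+\omega X)e(\Phi)$, so that $DK_E=e(x)U_E$. From $\tan\pi y=i(1-e(y))/(1+e(y))$ we get
\begin{equation}\label{cayley}
(1+D)(H-E)=(1-e(x)U_E)\,G_E^{-1}.
\end{equation}
In particular, if $E$ is real and $e(-x)$ is an eigenvalue of $U_E$ with eigenvector $u$, then $G_Eu$ is an eigenvector of $H$ with eigenvalue $E$.

For $\im E<0$ we have $\norm{K_E}<1$, and~\eqref{cayley} gives
$$(H-E)^{-1}=G_E+2i\lambda\,G_E(1-DK_E)^{-1}DG_E .$$
Let $\mathcal R(z,E)$ be the right side with $e(x)$ replaced by $z$. It is holomorphic in $|z|\le1$, so it is the Poisson integral of its boundary values. For $|z|<1$ it extends continuously to real $E$. There $G_E=-K_EG_E^*$, and for every vector $f$,
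$$-\im\ip{\mathcal R(z,E)f}{f}=\lambda\re\big\langle(1+zU_E)(1-zU_E)^{-1}G_E^*f,\ G_E^*f\big\rangle .$$

Let $\mu_x$ be the spectral measure of $H(x,\omega)$ for $f$. Let $\mu^E$ be that of $U_E$ for $G_E^*f$, with the circle parametrized by $e(-x)$. By Stieltjes inversion, the last identity says that the two measures
$$dx\,\mu_x(dE)\qquad\text{and}\qquad\frac\lambda\pi\,dE\,\mu^E(dx)$$
on $\T\times\R$ have the same Poisson integrals in $x$. Hence they are equal.

The second measure is carried by the Borel set of pairs $(x,E)$ for which $x$ is an atom of $\mu^E$. Therefore, for almost every $x$, the measure $\mu_x$ is carried by the eigenvalues of $H(x,\omega)$. Letting $f$ run over the standard basis completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{AM} M.~Aizenman and S.~Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. \textbf{157} (1993), 245--278.

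\bibitem{BS} A.~B\"ottcher and B.~Silbermann, \emph{Analysis of Toeplitz operators}, 2nd ed., Springer, 2006.

\bibitem{Bourgain} J.~Bourgain, \emph{Estimates on Green's functions, localization and the quantum kicked rotor model}, Ann. of Math. \textbf{156} (2002), 249--294.

\bibitem{BG} J.~Bourgain and M.~Goldstein, \emph{On nonperturbative localization with quasi-periodic potential}, Ann. of Math. \textbf{152} (2000), 835--879.

\bibitem{BJ} J.~Bourgain and S.~Jitomirskaya, \emph{Anderson localization for the band model}, Geometric aspects of functional analysis, Lecture Notes in Math. 1745, Springer, 2000, 67--79.

\bibitem{CCIF} G.~Casati, B.~V.~Chirikov, F.~M.~Izrailev and J.~Ford, \emph{Stochastic behavior of a quantum pendulum under a periodic perturbation}, Lecture Notes in Phys. 93, Springer, 1979, 334--352.

\bibitem{CG} G.~Casati and I.~Guarneri, \emph{Non-recurrent behaviour in quantum dynamics}, Comm. Math. Phys. \textbf{95} (1984), 121--127.

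\bibitem{CW} C.~Cedzich and A.~H.~Werner, \emph{Anderson localization for electric quantum walks and skew-shift CMV matrices}, Comm. Math. Phys. \textbf{387} (2021), 1257--1279.

\bibitem{CIS} B.~V.~Chirikov, F.~M.~Izrailev and D.~L.~Shepelyansky, \emph{Dynamical stochasticity in classical and quantum mechanics}, Soviet Sci. Rev. C \textbf{2} (1981), 209--267.

\bibitem{DT} D.~Damanik and S.~Tcheremchantsev, \emph{Upper bounds in quantum dynamics}, J. Amer. Math. Soc. \textbf{20} (2007), 799--827.

\bibitem{DF} S.~De Bi\`evre and G.~Forni, \emph{Transport properties of kicked and quasiperiodic Hamiltonians}, J. Stat. Phys. \textbf{90} (1998), 1201--1223.

\bibitem{FGP} S.~Fishman, D.~R.~Grempel and R.~E.~Prange, \emph{Chaos, quantum recurrences, and Anderson localization}, Phys. Rev. Lett. \textbf{49} (1982), 509--512.

\bibitem{Furstenberg} H.~Furstenberg, \emph{Strict ergodicity and transformation of the torus}, Amer. J. Math. \textbf{83} (1961), 573--601.

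\bibitem{GK} I.~C.~Gohberg and M.~G.~Krein, \emph{Introduction to the theory of linear nonselfadjoint operators}, Amer. Math. Soc., 1969.

\bibitem{HS} R.~Han and W.~Schlag, \emph{Non-perturbative localization for quasi-periodic Jacobi block matrices}, arXiv:2309.03423.

\bibitem{Herman} M.~Herman, \emph{Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2}, Comment. Math. Helv. \textbf{58} (1983), 453--502.

\bibitem{IS} F.~M.~Izrailev and D.~L.~Shepelyanskii, \emph{Quantum resonance for a rotator in a nonlinear periodic field}, Theoret. Math. Phys. \textbf{43} (1980), 553--561.

\bibitem{Kato} T.~Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem{Klein} S.~Klein, \emph{Anderson localization for one-frequency quasi-periodic block Jacobi operators}, J. Funct. Anal. \textbf{273} (2017), 1140--1164.

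\bibitem{KS} S.~Kotani and B.~Simon, \emph{Stochastic Schr\"odinger operators and Jacobi matrices on the strip}, Comm. Math. Phys. \textbf{119} (1988), 403--429.

\bibitem{SY} J.~Shi and X.~Yuan, \emph{Anderson localization for the quantum kicked rotor model}, arXiv:1909.13763.

\bibitem{SW} Y.~Shi and L.~Wen, \emph{All coupling Anderson localization in the quantum kicked rotor model}, arXiv:2611.18320.

\bibitem{Sion} M.~Sion, \emph{On general minimax theorems}, Pacific J. Math. \textbf{8} (1958), 171--176.

\bibitem{Zhang} X.~Zhang, \emph{Anderson localization for block Jacobi operators with quasi-periodic meromorphic potential}, arXiv:2303.01072.

\end{thebibliography}

\end{document}
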